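\documentclass[11pt]{amsart}
\usepackage{amssymb}
\renewcommand{\theenumi}{(\roman{enumi})}
\renewcommand{\labelenumi}{\theenumi}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\bC}{{\mathbb C}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\nm}[1]{\|#1\|}
\newcommand{\rd}[1]{\lfloor #1\rfloor}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{saynum}[thm]{}

\begin{document}
\title[Effective boundedness]{Effective boundedness of stable pairs
and the Ackermann hierarchy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
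\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

\begin{saynum}
Alexeev's construction of complete moduli \cite{Ale96} starts from the
Boundedness Conjecture. It predicts that, once the dimension and the
volume $(K+B)^n$ of a stable pair are fixed, a fixed multiple $N(K+B)$
is Cartier and very ample. This was proved for surfaces in \cite{Ale94}
and in all dimensions by Hacon, McKernan and Xu \cite{HMX18}. The same
authors proved that the volumes satisfy the descending chain condition
\cite{HMX14}, so there is a gap in the set of volumes above every number.
Their proofs estimate neither $N$ nor the gap. We estimate both, in
every dimension.
\end{saynum}

\begin{saynum}
A bounded interval can contain infinitely many volumes, and the
denominator of $(K+B)^n$ divides $N^n$. So an estimate for $N$ has to
involve this denominator. The answer is expressed by the Ackermann functions
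\[
 F_1(x)=2x,\qquad F_{k+1}(x)=F_k^{(x)}(1),
\]
where $F^{(j)}$ is the $j$-fold iterate. Thus $F_2(x)=2^x$, and $F_3(x)$
is a tower of height $x$. We work over $\bC$. The coefficients $1$ and
$1-1/k$, $k\ge1$, are called \emph{standard}.
\end{saynum}

\begin{thm}\label{thm:main}
For $n\ge2$ and $V>0$ there is an integer $C=C(n,V)$ with the following
property. Let $v\le V$ be a rational number with denominator $q$. Let
$(X,B)$ be an $n$-dimensional stable pair with standard coefficients such that
\[
 v\le (K_X+B)^n\le v+\frac1{F_{n+1}^{(C)}(q)}.
\]
Then $(K_X+B)^n=v$, and $N(K_X+B)$ is Cartier and very ample for some
$0<N\le F_{n+1}^{(C)}(q)$.
\end{thm}

Functions of this size are unavoidable in Theorem \ref{thm:main}: the
subscript $n+1$ is optimal to within one.

\begin{thm}\label{thm:lower}
Let $n\ge2$ and $k\ge1$, and let $q$ be large in terms of $n$. Put
$v=(2k+1)^n-1/q$. There is a normal $n$-dimensional stable pair with
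reduced boundary such that
\[
 v<(K_X+B)^n\le v+\frac1{F_n^{(k)}(q)}.
\]
\end{thm}

\begin{saynum}
The theorems leave the following open. The number of iterations $C(n,V)$
comes from Noetherian arguments and is not computed; what is explicit is
the dependence on $q$. We do not decide between $F_n$ and $F_{n+1}$.
Theorem \ref{thm:lower} concerns the gap, and we prove no matching lower
bound for $N$. Theorem \ref{thm:main} uses two results from 2026
preprints, the existence of good minimal models and the uniform index
theorems. They are stated in \ref{thm:known}.
\end{saynum}

\begin{saynum}
The closest earlier effective results are in low dimension. Alexeev and
Mori \cite{AM04} bound the volumes of log surfaces from below. Rana and
Urz\'ua \cite{RU19} bound a T-singularity of a nonrational stable surface
in terms of $K^2$. Cascini and Zhang \cite{CZ14} prove effective finite
generation for surfaces and threefolds. Accumulation of volumes of
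surfaces is studied by Alexeev and Liu \cite{AL19}.
\end{saynum}

\begin{saynum}
As in \cite{HMX13}, we describe a stable pair by toroidal vanishing
conditions on a bounded log smooth pair. Relaxing these conditions by a
parameter $t$ gives models $X_t$, whose Cartier indices we bound in terms
of $1/t$. For this we use local volumes, following \cite{HQZ25,HLZ25}.
The main point is to estimate when the $X_t$ stop changing. We do this by
counting the steps in Shokurov's special termination \cite{Fuj07}, and
each dimension of strata costs one level of the hierarchy. The same
growth is known for Dickson's lemma \cite{FFSS11}.

The strata need not be of general type, and local volumes alone do not
control them. The new ingredient that handles them is Theorem
\ref{thm:error}. Sections \ref{sec:models}--\ref{sec:index} deduce Theorem
\ref{thm:main} from it. Section \ref{sec:examples} proves Theorem
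\ref{thm:lower} and is independent of the rest.
\end{saynum}

\section{Definitions and known results}

\begin{saynum}
A \emph{stable pair} is a projective semi log canonical (slc) pair with
$K+B$ ample. We follow \cite{KM98,Kol13} for singularities and write
$a(\nu;X,B)$ for the log discrepancy of a divisorial valuation $\nu$.
The \emph{strata} of an slc pair are the images of the components and of
the lc centers of its normalization, with the conductor added to the boundary.
\end{saynum}

\begin{defn}\label{defn:level}
A function has \emph{level $k$} if it is bounded by a fixed iterate of
$F_k$. It is \emph{elementary} if it has level $2$.
\end{defn}

If $g$ has level $k\ge2$ and $h$ is elementary, then
$x\mapsto g^{(h(x))}(h(x))$ has level $k+1$. This follows from
$F_k^{(j)}(y)\le F_{k+1}(j+y)$.

\begin{defn}
Let $(T,E)$ be a projective log smooth pair with $E$ reduced. Put
\[
 \nm\nu=a(\nu;T,0),\qquad a_E(\nu)=a(\nu;T,E)=\nm\nu-\nu(E).
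\]
A \emph{weight} is a nontrivial monomial valuation $P$ at the generic
point of a stratum, with positive integer values $p_i$ on the components
of $E$ through that stratum. The other coordinates $p_i$ are set to $0$.
We write $P\ge P'$ if the center of $P$ lies in that of $P'$ and
$p_i\ge p_i'$ for all $i$.
\end{defn}

The weights are the valuations $k\ord_G$ with $k\ge1$ and $a_E(G)=0$.
They satisfy $\nm P=P(E)=\sum p_i$. All other prime divisors over $T$
have $a_E\ge1$. If $P\ge P'$, then $P(\Gamma)\ge P'(\Gamma)$ for all
$\Gamma\ge0$. By Dickson's lemma, every upward closed set of weights has
finitely many minimal elements, and such sets satisfy the ascending chain
condition.

The lc threshold on a smooth variety is at least the inverse of the
maximal multiplicity. So an effective $\bQ$-divisor $\Gamma$ of degree
at most $C$ satisfies
\begin{equation}\label{eq:skoda}
 \nu(\Gamma)\le C\nm\nu\quad\text{for all }\nu .
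\end{equation}

\begin{thm}[Known results]\label{thm:known}\leavevmode
\begin{enumerate}
\item\label{k:hmx} {\rm(\cite[1.3]{HMX14}, \cite[3.1]{HMX13})}
The volumes of normal $n$-dimensional stable pairs with standard
coefficients have a positive lower bound. Those of volume at most $V$
are log birationally bounded.
\item\label{k:gmm} {\rm(OpenAI \cite{OAI26a}; \cite[1.1]{HJL26})}
A projective lc pair with $K+B$ pseudoeffective has a good minimal model.
In particular its log canonical ring is finitely generated.
\item\label{k:index} {\rm(\cite[1.2, 1.5]{HLS26}; see also OpenAI \cite{OAI26b})}
There is an integer $N_n>0$ with the following properties for projective
lc pairs $(S,\Delta)$ of dimension at most $n$ with standard coefficients.
If $K_S+\Delta$ is pseudoeffective, then $|\rd{N_n(K_S+\Delta)}|$ defines
the Iitaka fibration, and the Iitaka volume is at least $N_n^{-n}$.
If $K_S+\Delta\sim0$, then crepant birational self-maps act on
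$H^0(K_S+\Delta)$ by $N_n$-th roots of unity.
\item\label{k:xz} {\rm(\cite[1.4]{XZ21})}
At a klt point $x$ of an $s$-dimensional pair $(S,\Omega)$, a
$\bQ$-Cartier Weil divisor has index at most $s^s/\widehat{\vol}$. Here
$\widehat{\vol}$ is the infimum of $a(\nu;S,\Omega)^s\vol(\nu)$ over
divisorial valuations centered at $x$.
\item\label{k:cone} {\rm(\cite[1.1]{Fuj11})}
Let $(S,\Omega)$ be a normal projective pair with $\Omega\ge0$. Then
$\overline{NE}(S)$ is spanned by its $(K+\Omega)$-nonnegative part, by
the closed cone of curves in the non-lc locus, and by curves $\gamma$
with $0<-(K+\Omega)\gamma\le2\dim S$.
\item\label{k:va} {\rm(\cite{Fuj16})}
If $(X,B)$ is stable and $I(K+B)$ is Cartier, then $cI(K+B)$ is very
ample for some $c$ depending only on $\dim X$.
\end{enumerate}
\end{thm}

We use \ref{k:xz} in the following form.

\begin{lem}\label{lem:index}
Let $(S,\Omega)$ be klt at a closed point $x$, with $\dim S=s$. Let $M$
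be a $\bQ$-Cartier divisor and $\rho>0$. Suppose that for every
divisorial $\nu$ centered at $x$ and all sufficiently divisible $k$ there
is a subspace of $H^0(kM)$, of dimension at least $(1+o(1))k^s/s!$, whose
nonzero elements have $\nu$-order at most $k\rho\,a(\nu;S,\Omega)$. Then
$\bQ$-Cartier Weil divisors have index at most $(s\rho)^s$ at $x$.
\end{lem}
\begin{proof}
The subspace injects into the quotient of $\cO_{S,x}$ by the ideal of
functions of order greater than $k\rho\,a(\nu;S,\Omega)$. Hence
$\widehat{\vol}\ge\rho^{-s}$.
\end{proof}

\section{Linear systems with toroidal conditions}

In this section $(T,E)$ is projective and log smooth, $E$ is reduced,
and $L=K_T+E$. We fix a very ample $A$ with $A-E\sim\Theta\ge0$. For a
set $\cP$ of weights and a rational $t\ge0$, put
\[
 \Lambda(\cP,t)=\{\Gamma\in|L+tA|_\bQ : P(\Gamma)\ge1\text{ for all }P\in\cP\}.
\]
The next theorem removes a small ample twist at a polynomial cost. It
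needs no bigness assumption.

\begin{thm}\label{thm:error}
Let $(T,E,A)$ vary in a bounded family. There is a constant $C$ with the
following property. Suppose that $M\ge2$, that $\nm P\le M$ for all
$P\in\cP$, and that $t\le M^{-C}$. Then for every
$\Gamma\in\Lambda(\cP,t)$ and every divisorial valuation $\nu$ there is
$\Gamma'\in\Lambda(\cP,0)$ with
\[
 \nu(\Gamma')\le\nu(\Gamma)+M^Ct\nm\nu .
\]
\end{thm}

We first prove three lemmas for a fixed $T$. The first is a relative
form of Izumi's inequality.

\begin{lem}\label{lem:izumi}
Let $K\supset\bC$ be a subfield of $\bC(T)$ that is algebraically closed
in it. Let $F$ be a normal projective model of $\bC(T)$ over $K$, of
dimension $f\ge1$. Let $F\to\bP^f_K$ be a general linear projection,
with affine coordinates $x=(x_1,\dots,x_f)$. Let $(b_i)$ be a basis of
$\bC(T)$ over $K(x)$ consisting of elements integral over $K[x]$.

There is a constant $C$ such that, if $g\in\bC(T)$ has poles on $F$ only
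at infinity and of order at most $k\ge1$, then every coefficient $c\in K$
of the polynomials $\Tr(gb_i)\in K[x]$ satisfies
\[
 \mu(c)\ge\mu(g)-Ck\nm\mu\quad\text{for all divisorial }\mu .
\]
\end{lem}
\begin{proof}
Implied constants below are independent of $g$, $k$ and $\mu$. The
valuation $\mu$ has two properties:
\begin{itemize}
\item[(a)] a fixed nonzero rational function has order $O(\nm\mu)$;
\item[(b)] a fixed derivation lowers orders by at most $O(\nm\mu)$.
\end{itemize}
Property (a) is \eqref{eq:skoda}. For (b), take coordinates $z_i$ near
the center of $\mu$. The form $(du/u)\wedge dz_2\wedge\cdots$ has at most
a logarithmic pole along the divisor of $\mu$. Therefore
$\mu(\partial u/\partial z_1)\ge\mu(u)-\nm\mu$.

Put $K'=K(x_1,\dots,x_{f-1})$ and $\partial=\partial/\partial x_f$. By
Bertini's theorem, $\bC(T)$ is the function field of a smooth
geometrically connected curve over $K'$, say of genus $\gamma$. On this
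curve $g$ has degree $d=O(k)$. Let $\mu'$ be any extension to $\bC(T)$
of the Gauss valuation on $K'(x_f)$ attached to $\mu|_{K'}$. We claim that
\begin{equation}\label{eq:osc}
 |\mu(g)-\mu'(g)|=O(k\nm\mu).
\end{equation}

The valuation $\mu'$ satisfies (a), as one sees from the minimal
polynomials of a function and of its inverse. It also satisfies (b) for
$\partial$. Indeed, the Gauss valuation does, and in residue
characteristic $0$ a logarithmic derivation of a discrete valuation ring
stays logarithmic in finite extensions. For the same reason, (b) persists
when we extend $\mu$ and $\mu'$ to $K''\bC(T)$, for $K''/K'$ finite and
Galois. The Galois group acts transitively on the extensions of
$\mu|_{K'}$ and fixes $\bC(T)$. So we can choose the two extensions to
agree on $K''$.

Let $u_1,\dots,u_r\in\bC(T)$ be a basis of the Riemann--Roch space $U$ of
a fixed divisor of degree at least $2\gamma+1$ on the curve. Their
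Wronskian with respect to $\partial$ is nonzero. If $u=\sum\lambda_iu_i$
with $\lambda_i\in K''$, Cramer's rule writes each $\lambda_i$ as a fixed
linear combination of $u,\partial u,\dots,\partial^{r-1}u$. By (a) and
(b), both $\mu(u)$ and $\mu'(u)$ differ from $\min\mu(\lambda_i)$ by
$O(\nm\mu)$.

Let $y_1,\dots,y_d$ be the geometric zeros of $g$ and $y'_1,\dots,y'_d$
its poles. Fix an effective divisor $R_0$ of degree $\gamma$. Choose
effective divisors $R_j\sim R_{j-1}+y_j-y'_j$, with $R_d=R_0$. These
equivalences write $g$ as a product of $d$ functions of degree at most
$\gamma+1$, up to a constant. By Riemann--Roch, each factor is a ratio of
two elements of $U\otimes K''$, for a suitable $K''$. This proves
\eqref{eq:osc}.

By \eqref{eq:osc}, the Gauss valuation of $\Tr(gb_i)$ is at least
$\mu(g)-O(k\nm\mu)$. This bounds from below the $\mu$-orders of its
coefficients in $K[x_1,\dots,x_{f-1}]$. Those are polynomials of degree
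$O(k)$. Taylor's formula recovers their own coefficients by $O(k)$
differentiations and $O(k)$ multiplications by the $x_j$. We conclude by
(a) and (b).
\end{proof}

\begin{saynum}
Fix an upward closed set $\cU$ of weights. Let $Y\to T$ be a toroidal log
resolution extracting the minimal elements $k\ord_G$ of $\cU$. Give each
such $G$ the coefficient $1-1/k$, and give the other components of the
preimage of $E$ the coefficient $1$. This defines an lc pair
$(Y,\Delta_Y)$, and $\Lambda(\cU,t)$ is identified with
$|K_Y+\Delta_Y+tA|_\bQ$.

Suppose that $K_Y+\Delta_Y$ is pseudoeffective. Let $Y'$ be a good
minimal model and $Y'\to W$ its Iitaka fibration. Let $R$ be a
sufficiently divisible Veronese subring of the log canonical ring. We
regard its homogeneous elements as sections of multiples of $L$.
\end{saynum}

\begin{lem}\label{lem:project}
There is a constant $C$ such that for $t\le1/C$, $\Gamma\in\Lambda(\cU,t)$
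and any divisorial $\nu$, there is $\Gamma_1\in\Lambda(\cU,0)$ with
\[
 \nu(\Gamma_1)\le\nu(\Gamma)+Ct\nm\nu,\qquad
 \mu(\Gamma_1)\ge\mu(\Gamma)-Ct\nm\mu\quad\text{for all divisorial }\mu .
\]
\end{lem}
\begin{proof}
If $K_Y+\Delta_Y$ is not pseudoeffective, then $\Lambda(\cU,t)$ is empty
for small $t$. Otherwise put $K=\bC(W)$, and let $F$ be the generic fiber
of $Y'\to W$. Fix $0\ne\omega\in R$, of degree $m_0>0$.

We may assume $t>0$. Write $m\Gamma=\operatorname{div}s$ with
$s\in H^0(mL+kA)$, where $k=mt$ and $m$ is divisible. On $F$ the section
$\omega$ has no zeros. So we can fix an embedding of $F$ and a rational
section $\alpha$ of $A$, independently of $s$, such that
\[
 s=g\,\omega^{m/m_0}\alpha^k
\]
with $g$ as in Lemma \ref{lem:izumi}. Expand
$g=\sum\Tr(gb_i)b_i^\vee$ in the dual basis. This gives $g=\sum c_jh_j$,
where $c_j\in K$ and each $h_j$ is some $b_i^\vee$ times a monomial in
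$x$ of degree $O(k)$. (If $\dim F=0$, take $c_1=g$ and $h_1=1$.)

Put $s_j=c_j\omega^{m/m_0}$. By Lemma \ref{lem:izumi},
$\mu(s_j)\ge\mu(s)-O(k\nm\mu)$ for all $j$ and $\mu$. By the ultrametric
inequality, $\nu(s_j)\le\nu(s)+O(k\nm\nu)$ for some $j$, which we fix.

View $s_j$ as a rational section of a multiple of the polarization of
$W$. Over the generic point of a prime divisor $w\subset W$ outside a
fixed finite set, the following hold: $Y'\dashrightarrow W\times\bP^f$ is
a finite morphism, and $\omega$, $\alpha$ and the $b_i$ are units along
the components of the fiber. Then $g$ is regular along these components,
so $c_j$ and $s_j$ are regular at $w$. At the finitely many other $w$,
the pole of $s_j$ has order $O(k)$. To see this, apply the lower bound to
a divisor of $Y'$ dominating $w$.

Hence $s_j\theta^k\in R$ for a fixed homogeneous $0\ne\theta\in R$. Let
$\Gamma_1$ be the divisor of this element divided by its degree, which is
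$m+O(k)$. Both estimates follow, using \eqref{eq:skoda}.
\end{proof}

Call a stratum of $(T,E)$ \emph{vertical} if some nonzero homogeneous
element of $R$ vanishes on it, and \emph{horizontal} otherwise.

\begin{lem}\label{lem:truncate}
Suppose that $K_Y+\Delta_Y$ is pseudoeffective. There are a divisor
$\Gamma_*\in\Lambda(\cU,0)$ and a finite set $\cQ$ of weights such that
every weight $P$ either satisfies $P(\Gamma_*)\ge2$, or agrees on
$\Lambda(\cU,0)$ with some $P^\flat\in\cQ$.
\end{lem}
\begin{proof}
Let $S'\subset S$ be strata with $S$ horizontal, and let $J$ index the
components of $E$ through $S$. Fix positive integers on the other
components through $S'$. They define a monomial valuation $w$ on $S$,
which is trivial if $S'=S$. Let $P$ be a weight with center $S'$ and with
these coordinates outside $J$. We claim that if its coordinates in $J$
are all large, then $P(s)=w(s|_S)$ for all homogeneous $s\in R$.

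Since $S$ is horizontal, $w$ induces a valuation of $K=\bC(W)$, which is
divisorial or trivial. Its valuation ring is therefore a localization of
a finitely generated $\bC$-algebra. Write the generators and a
uniformizer as ratios of elements of $R$. Suppose that the
$J$-coordinates of $P$ exceed the $w$-orders of these elements and of
$\omega$. Then each of them has the same order and the same initial form
for $P$ as for $w$. So $P$ and $w$ have the same center on the algebra
and the same value on the uniformizer. They agree on $K$ and on $\omega$,
which proves the claim.

Choose $0\ne s_*\in R$ of degree $m_*>0$ vanishing on all vertical
strata, and put $\Gamma_*=\operatorname{div}(s_*)/m_*$. Let $d=\dim T$.
Choose $2m_*=N_0<N_1<\dots<N_d$ so that the claim applies whenever the
coordinates outside $J$ are at most $N_j$ and those in $J$ are at least
$N_{j+1}$. Let $\cQ$ consist of the weights with all coordinates at most $N_d$.

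If $P\notin\cQ$, then some interval $(N_j,N_{j+1}]$ contains no
coordinate of $P$. Let $J$ index the coordinates above this interval, and
let $S$ be the corresponding stratum through the center of $P$. If $S$ is
vertical, then $P(s_*)\ge2m_*$. If $S$ is horizontal, lower the
$J$-coordinates to $N_{j+1}$ to obtain $P^\flat$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:error}]
We prove the statement for the systems $\Lambda(\cU\cup\cP,t)$, where
$\cU$ is a fixed upward closed set and $C$ may depend on $\cU$. The
theorem is the case $\cU=\emptyset$.

By induction on the dimension of the base of the family, we may shrink
the base and pass to finite covers. So we may assume that the strata, and
hence the weights, of all fibers are identified. The three lemmas use
only finitely many models, morphisms, sections and derivations. Choose
these on the geometric generic fiber and spread them out. (If
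$K_Y+\Delta_Y$ is not pseudoeffective, spread out a covering family of
curves on which it is negative.) Then the constant of Lemma
\ref{lem:project} and the set $\cQ$ serve all fibers. By the ascending
chain condition, we may also assume the statement for every upward closed
set strictly containing $\cU$.

Let $\Gamma\in\Lambda(\cU\cup\cP,t)$, and take $\Gamma_1$ from Lemma
\ref{lem:project}. With $\varepsilon=CMt$, where $C$ is the constant of
that lemma, we have $P(\Gamma_1)\ge1-\varepsilon$ for all $P\in\cP$.

Suppose first that $P^\flat\in\cU$ for every $P\in\cP$ with
$P(\Gamma_*)<2$. Take $\Gamma'=(1-\varepsilon)\Gamma_1+\varepsilon\Gamma_*$.
For these $P$ we have $P(\Gamma')=P^\flat(\Gamma')\ge1$. For the others,
$P(\Gamma')\ge(1-\varepsilon)^2+2\varepsilon\ge1$.

Otherwise, some $P\in\cP$ has $P^\flat\notin\cU$. Then
$P^\flat(\Gamma_1)=P(\Gamma_1)\ge1-\varepsilon$, and therefore
\[
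 \Gamma_1+\varepsilon(E+\Theta)\in
 \Lambda(\cU\cup\{P^\flat\}\cup\cP,\varepsilon).
\]
Apply the statement for the upward closure of $\cU\cup\{P^\flat\}$. Only
finitely many such sets occur, because $\cQ$ is finite.

In both cases \eqref{eq:skoda} gives the bound for $\nu(\Gamma')$.
\end{proof}

\section{The models attached to a stable pair}\label{sec:models}

In Sections \ref{sec:models}--\ref{sec:index}, $(X,B)$ is as in Theorem
\ref{thm:main}. The letter $C$ denotes constants and $h$ denotes
increasing elementary functions with $h(y)\ge2y$. They depend only on $n$
and $V$, and may be enlarged from line to line.

\begin{saynum}
Let $(X^\nu,B^\nu)$ be the normalization, with the conductor included in
$B^\nu$. By \ref{thm:known}\ref{k:hmx}, it has at most $C$ components.
Moreover, it is birational to a log smooth pair $(Z,E)$ from a bounded
family, where the reduced divisor $E$ contains the strict transform of
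$B^\nu$ and all divisors exceptional over $X^\nu$. We treat the
components simultaneously, and volumes are summed over them. Put
$L=K_Z+E$. Choose $A$ in the family so that $A\pm E'$ is very ample for
all reduced $0\le E'\le E$. Theorem \ref{thm:error} then applies
uniformly to all strata $(T,E_T)$ of $(Z,E)$.

Let $\cP$ be the finite set of weights $k\ord_G$, where $G$ is a prime
divisor on $X^\nu$ with $a_E(G)=0$ and with coefficient $1-1/k$ in
$B^\nu$. We allow $k=1$. Neither the number nor the size of these weights
is bounded. For rational $0\le t\le1/2$, put
\[
 \Lambda_t=\{\Gamma\in|L+tA|_\bQ: P(\Gamma)\ge1-t\nm P\text{ for }P\in\cP\},
 \qquad \sigma_t(\nu)=\inf_{\Gamma\in\Lambda_t}\nu(\Gamma).
\]
The function $\sigma_t(\nu)$ is nonnegative, nonincreasing and convex in $t$.

Divisors on $X^\nu$ with $a_E\ge1$ impose no condition on log
pluricanonical forms of $(Z,E)$. Hence $\Lambda_0=|K_{X^\nu}+B^\nu|_\bQ$, and
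\begin{equation}\label{eq:true}
 a(\nu;X^\nu,B^\nu)=a_E(\nu)+\sigma_0(\nu).
\end{equation}
\end{saynum}

\begin{lem}\label{lem:volume}
The volume $v_t$ of the linear system $\Lambda_t$ satisfies
$v_0\le v_t\le v_0+Ct$.
\end{lem}
\begin{proof}
The first inequality is clear. For the second, work on one component. On
a common resolution, $M=K_{X^\nu}+B^\nu$ is nef and $M\le L$. So
$M^{n-1}A\le\vol(L+A)\le C$, while $M^n\ge1/C$. By Siu's inequality
\cite[2.2.15]{Laz04}, $\kappa M-A$ is big for some $\kappa\le C$. This
gives $\Gamma_*\in|\kappa L-A|_\bQ$ with $P(\Gamma_*)\ge\kappa$ for all
$P\in\cP$.

Take $\Theta\in|A-E|$. If $\Gamma\in\Lambda_t$, then
$\Gamma+t(E+\Theta)+2t\Gamma_*$ lies in $(1+2\kappa t)\Lambda_0$. Hence
$v_t\le(1+2\kappa t)^nv_0$.
\end{proof}

\begin{saynum}\label{say:models}
Let $Y\to Z$ be a toroidal log resolution extracting $\cP$, and let
$\Theta'\in|A+E|$ be general. For a component $G$ of the preimage of $E$,
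put $b_G=1-1/k$ if $k\ord_G\in\cP$, and $b_G=1$ otherwise. For $t>0$ the
boundary
\[
 \Omega_t=t\Theta'_Y+\sum_G\max\{0,\min\{b_G,1-t\nm G\}\}\,G
\]
is klt and big, and $|K_Y+\Omega_t|_\bQ$ is identified with $\Lambda_t$.
(The maximum with $0$ only adds a fixed divisor exceptional over $Z$.)
Let $X_t$ be its ample model, with polarization $L_t=K_{X_t}+\Omega_t$. Then
\begin{equation}\label{eq:klt}
 a(\nu;X_t,\Omega_t)=a\big(\nu;Z,(1-t)E+t\Theta'\big)+\sigma_t(\nu)\ge t\nm\nu .
\end{equation}

A \emph{wall} is a value of $t$ at which some $\sigma_t(\nu)$ is not
locally affine. By \cite[1.1.5]{BCHM10}, walls are rational and can
accumulate only at $0$. The open intervals between them are the
\emph{chambers}. On a chamber the model $X_t$ is constant, and so are
\[
 \phi(\nu)=-\frac{d\sigma_t(\nu)}{dt}\ge0,\qquad
 a(\nu)=a_E(\nu)+\sigma_t(\nu)+t\phi(\nu)\ge0 .
\]
By convexity, both are nondecreasing as $t$ decreases.

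A prime divisor $G$ on $X_t$ comes from $Y$ and is not a fixed component
there. So $(a(G),\phi(G))$ is one of
\begin{equation}\label{eq:types}
 (0,0),\qquad(1,0),\qquad(1/k,\nm G)\ \text{ with }k\nm G\le1/t .
\end{equation}
Thus, on a chamber,
\[
 L_t=D+tH,\qquad D=K_{X_t}+\Delta .
\]
Here $D$ and $H$ are $\bQ$-Cartier, $H$ is an integral Weil divisor, and
$\Delta$ has standard coefficients. The log discrepancies of
$(X_t,\Delta)$ are the numbers $a(\nu)$.
\end{saynum}

\begin{saynum}\label{say:strata}
A stratum $T$ of $(Z,E)$ \emph{survives} in a chamber if it is not
contained in every member of $\Lambda_t$. We have
$\Lambda_t\supset\Lambda_{t'}+|(t-t')A|_\bQ$ for $t'<t$ in the chamber.
So $Z\dashrightarrow X_t$ is an isomorphism near the generic point of a
surviving stratum, and it identifies $E$ with $\Delta$ there. If
$a(\nu)=0$, then the center of $\nu$ on $Z$ is a surviving stratum.
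Therefore $(X_t,\Delta)$ is dlt, and its strata $S$ are the transforms of
the surviving strata $T$.

By adjunction, $D_S=D|_S=K_S+\Delta_S$, where $(S,\Delta_S)$ is dlt with
standard coefficients. The divisor $\rd{\Delta_S}$ is the union of the
smaller strata in $S$. For valuations of $\bC(T)$ we define $\sigma^T_t$,
$\phi^T$ and $a^T$ by the same formulas, using $(T,E_T)$ and the
restrictions $\Gamma|_T$. They have the same convexity and monotonicity
properties. Restricting fixed parts to $T$ on a resolution shows that
$a^T(\nu)=a(\nu;S,\Delta_S)$. For such valuations, $\nm\nu$ is computed on $T$.
\end{saynum}

\begin{defn}
A stratum $S$ of $X_t$ is \emph{$R$-controlled}, for $R\ge2$, if
\begin{itemize}
\item[(A)] $\nm\nu\le R\,a^T(\nu)$ whenever the center of $\nu$ on $S$ is
not contained in $\rd{\Delta_S}$;
\item[(B)] $\phi^T(G)\le R\,a^T(G)$ for every prime divisor $G$ on $S$.
\end{itemize}
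\end{defn}

\begin{saynum}\label{say:wall}
Let $\tau$ be a wall. Let $X^-$ and $X^+$ be the models for $t$ slightly
larger and slightly smaller than $\tau$. Both map to $X_\tau$, and $-D^-$
and $D^+$ are ample over $X_\tau$. On a common resolution, $D^--D^+$ is
effective and anti-nef over $X_\tau$, with coefficients
\begin{equation}\label{eq:jump}
 a^+(\nu)-a^-(\nu)=\tau\big(\phi^+(\nu)-\phi^-(\nu)\big).
\end{equation}
By the negativity lemma \cite[3.39]{KM98}, its support is the full
preimage of a closed subset $\Sigma\subset X_\tau$. Over the complement of
$\Sigma$, both maps are isomorphisms.

Suppose that $T$ survives on both sides, with transforms $S^\pm$. Then
$a^T(\nu)$ increases strictly if and only if the center of $\nu$ maps
into $\Sigma$. We say that the wall \emph{meets} $T$ if the image of $S^-$
meets $\Sigma$. It is \emph{bad} for $T$ if $a^T(G)$ increases strictly
for some prime divisor $G$ on $S^+$.

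A wall that meets $T$ and is not bad for $T$ contracts a curve of $S^-$.
Indeed, if $S^-\to X_\tau$ is finite, then $S^+\to S^-$ is a morphism.
The difference $D_{S^-}-D_{S^+}$ is then a nonzero effective divisor on
$S^+$, so the wall is bad.
\end{saynum}

\begin{lem}\label{lem:good}
For every integer $y\ge2$ there are a number $t\in[1/(2y),1/y]$ that is
not a wall, and an integer $m\le h(y)$, with the following properties. The
divisors $mD$ and $mH$ are Cartier on $X_t$, the divisor $mL_t$ is very
ample, and all strata of $X_t$ are $h(y)$-controlled.
\end{lem}
\begin{proof}
First let $t\ge1/(3y)$ lie in any chamber, and fix $\Gamma\in\Lambda_{t/2}$.
The divisors $(2/t)\Gamma+A'$, with $A'\in|A|_\bQ$, give members of
$|(2/t)L_t|_\bQ$ of $\nu$-order at most $C\nm\nu/t$. By \eqref{eq:klt},
Lemma \ref{lem:index} applies at every point with $\rho=C/t^2$. The
denominators of $\Delta$ are bounded by \eqref{eq:types}. So one integer
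$m_1\le h(y)$ makes $m_1D$ and $m_1H$ Cartier on all these models.

Next we show that a wall $\tau\ge1/(2y)$ has numerator at most $2nm_1$.
If $X^-\to X_\tau$ contracts a curve, then it contracts a curve $\gamma$
with $0<-D\gamma\le2n$, and $\tau=-D\gamma/H\gamma$. If not, the wall is
bad for a component of $Z$. Some divisor $G$ then has
$0<a^+(G)-a^-(G)\le1$, and we use \eqref{eq:jump}.

So $t=\ell/(\ell y+1)$, with $\ell=2nm_1+1$, is not a wall. By
\ref{thm:known}\ref{k:va} we obtain $m$, which we take with $mt\in\bZ$.
Condition (B) holds with $R=1/t$, because $a^T\ge t\phi^T$.

For (A), choose a closed point $x\in S\setminus\rd{\Delta_S}$ in the
center of $\nu$. A component $G$ of $\rd\Delta$ that does not contain $S$
does not contain $x$. Its degree with respect to $mL_t$ is at most
$Cm^{n-1}$, since $L_t|_G$ is nef and bounded above by the restriction of
$L+tA$. So a hypersurface of at most this degree contains $G$ and avoids $x$.

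The product of these hypersurfaces gives $\Gamma\in\Lambda_t$ such that
$m'\Gamma$ is integral for some $m'\le Cm^n$, and
$\nu(\Gamma|_T)=\sigma_t^T(\nu)$. The components of $E$ that do not
survive lie in every member of $\Lambda_t$. Hence $m'\Gamma|_T\ge E_T$, and
\[
 a^T(\nu)\ge a_{E_T}(\nu)+\nu(E_T)/m'\ge\nm\nu/m'. \qedhere
\]
\end{proof}

\section{Counting the walls}

The bounds in Lemma \ref{lem:good} deteriorate as $t\to0$. Theorem
\ref{thm:error} gives bounds away from the smaller strata that do not.

\begin{lem}\label{lem:nef}
There is a constant $C$ with the following property. Let $S$ be an
$R$-controlled stratum of $X_t$. Suppose that $D+uH$ is ample on $S$ for
some rational $u$ with $0<u\le\min\{t,R^{-C}\}$.
\begin{enumerate}
\item\label{n:index} At points outside $\rd{\Delta_S}$, every
$\bQ$-Cartier Weil divisor on $S$ has index at most $R^C$.
\item\label{n:nef} Suppose also that $R'D_S$ is Cartier and
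$u\le1/(3nR'R^C)$. If $0\le u'\le u$ and $D+u'H$ is nef on
$\rd{\Delta_S}$, then $D+u'H$ is nef on $S$.
\end{enumerate}
\end{lem}
\begin{proof}
Put $\ell_u=a^T-a_{E_T}-u\phi^T$. Then
$\ell_0\ge\ell_u\ge\sigma^T_t\ge0$. So a member of $|(D+uH)|_S|_\bQ$
corresponds to an effective $\Gamma\in|K_T+E_T+uA|_\bQ$. Its $\nu$-order
on $S$ is $\nu(\Gamma)-\ell_u(\nu)$.

Let $\cQ$ consist of the valuations $\ord_G/a^T(G)$, where $G$ is a prime
divisor on $S$ with $a_{E_T}(G)=0<a^T(G)$. These are weights because
$\Delta_S$ has standard coefficients. By (A) they have size at most $R$.
Every other divisor on $S$ has $\ell_0=0$. Hence
$\Lambda(\cQ,0)=|D_S|_\bQ$.

Given $\nu$, ampleness provides $\Gamma$ with $\nu(\Gamma)=\ell_u(\nu)$.
By (B), $Q(\Gamma)\ge1-uR$ for all $Q\in\cQ$. For $\Theta\in|A|_T-E_T|$,
it follows that $\Gamma+uR(E_T+\Theta)\in\Lambda(\cQ,(R+1)u)$. Theorem
\ref{thm:error} now gives $\Gamma_0\in\Lambda(\cQ,0)$ with
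\begin{equation}\label{eq:lip}
 \nu(\Gamma_0)-\ell_u(\nu)\le R^{C}u\nm\nu .
\end{equation}

The divisors $\Gamma_0/u+A'$, with $A'\in|A|_T|_\bQ$, give members of
$|(D/u+H)|_S|_\bQ$. By \eqref{eq:lip}, their $\nu$-order is at most
$(R^C+C)\nm\nu$. Part \ref{n:index} follows from (A) and Lemma
\ref{lem:index}.

By \eqref{eq:lip} and (A), the asymptotic order of $D_S$ at $\nu$ is at
most $R^Cu\,a^T(\nu)$, for every $\nu$ whose center is not contained in
$\rd{\Delta_S}$. By \ref{thm:known}\ref{k:gmm}, one system $|kD_S|$
computes all these orders. Let $\Xi\sim_\bQ D_S$ be $1/k$ times the
average of many general members of it. With $c=3nR'$, the pair
$(S,\Delta_S+c\Xi)$ is then lc outside $\rd{\Delta_S}$.

A curve $\gamma$ with $D_S\gamma<0$ has $(1+c)D_S\gamma<-2n$. So by
\ref{thm:known}\ref{k:cone}, the cone $\overline{NE}(S)$ is spanned by
its $D_S$-nonnegative part and the closed cone of curves in
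$\rd{\Delta_S}$. On the first, $D+u'H$ is nonnegative, being a convex
combination of $D$ and $D+uH$. On the second it is nonnegative by assumption.
\end{proof}

\begin{defn}
Write $I(y,z)=[1/z,1/y]$. This interval is \emph{$s$-quiet} if no stratum
ceases to survive at a wall in it, and no wall in it meets a stratum of
dimension at most $s$.
\end{defn}

An $n$-quiet interval contains no walls. An interval in which no stratum
ceases to survive is $0$-quiet.

\begin{lem}\label{lem:count}
Let $1\le s\le n$, and let $I(y,z)$ be $(s-1)$-quiet, with $z\ge2y$.
\begin{enumerate}
\item\label{c:number} At most $h(y)$ walls in $I(2y,z)$ are bad for a
stratum of dimension $s$.
\item\label{c:quiet} If no wall in $I(y,z)$ is bad for a stratum of
dimension $s$, then $I(h(y),z)$ is $s$-quiet.
\item\label{c:top} If $s=n$, then $I(h(y),z)$ is $n$-quiet in any case.
\end{enumerate}
\end{lem}
\begin{proof}
Take $t_0$ and $m$ from Lemma \ref{lem:good}, so that the strata of
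$X_{t_0}$ are $R$-controlled with $R\le h(y)$. Fix a surviving stratum
$T$ of dimension $s$; there are at most $C$ of these. For
$1/z\le t\le t_0$, the models $X_t$ are all isomorphic near the smaller
strata of $S$. Since $a^T$ only increases, (A) continues to hold with the
same $R$.

\ref{c:number} Let $G$ be a divisor responsible for a bad wall. Before the
wall, $a^T(G)<1$, so $\ord_G$ is a weight of $(T,E_T)$. Its center maps
into $\Sigma$ and thus avoids $\rd{\Delta_S}$. By (A), $\nm G\le R$ and
$a^T(G)\ge1/R$. There are at most $CR^n$ such divisors. Each time $G$ is
responsible for a bad wall, $a^T(G)$ rises to a new value of the form
$1/k$. This happens at most $R$ times.

\ref{c:quiet} If there are no bad walls, every divisor on a later
transform of $T$ is a divisor on the initial one, with the same $a^T$ and
$\phi^T$. So (B) also persists. For $t\le1/h(y)$, apply Lemma
\ref{lem:nef}\ref{n:index} with $u=t$. Near $\rd{\Delta_S}$ the index of
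$D_S$ is the initial one, and the denominators of $\Delta_S$ are at most
$R$ by (A). Hence one integer $R'\le h(y)$ makes $R'D_S$ Cartier for all
these $t$.

Suppose that a wall $\tau\le1/h(y)$ meets $T$. Apply Lemma
\ref{lem:nef}\ref{n:nef} to $S^-$, with $u'<\tau<u$ both close to $\tau$.
The divisor $D+u'H$ is ample on $\rd{\Delta_{S^-}}$, because $X^-$ and
$X^+$ agree there. So it is nef on $S^-$. But by \ref{say:wall} the wall
contracts a curve of $S^-$, and $D+u'H$ is negative on that curve. This
is a contradiction.

\ref{c:top} For $s=n$, condition (B) follows from (A) and
\eqref{eq:types}. So the preceding argument provides $R'$ and shows that
every wall $\tau\le1/h(y)$ is bad. For a divisor $G$ responsible for such
a wall, \eqref{eq:jump} and \eqref{eq:types} give
\[
 1/R'\le a^+(G)-a^-(G)\le\tau\nm G\le\tau R .
\]
Hence $\tau\ge1/(RR')$, and it suffices to enlarge $h$.
\end{proof}

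\begin{thm}\label{thm:chamber}
Let $g$ be an increasing elementary function with $g(y)\ge2y$. For every
$q$ there is $y>q$ such that $I(y,g(y))$ contains no walls and
$y\le F_{n+1}^{(C)}(q)$. Here $C$ depends only on $n$, $V$ and $g$.
\end{thm}
\begin{proof}
Fix $h$ as in Lemma \ref{lem:count}. Put $g_n=g$ and $g_{n-1}=g\circ h$.
For $s=n-1,\dots,1$, define $g_{s-1}(y)=y_{h(y)+1}$, where
\[
 y_0=2y,\qquad y_{j+1}=g_s(h(y_j))+1 .
\]
The function $g_{n-1}$ has level $2$, and each further step adds one
level. So $g_0$ has level $n+1$.

We claim that an $(s-1)$-quiet interval $I(y,g_{s-1}(y))$ contains an
$s$-quiet interval of the form $I(y',g_s(y'))$. For $s=n$ this is
\ref{lem:count}\ref{c:top}. For $s<n$, the interval contains the $h(y)+1$
disjoint intervals $I(y_j,g_s(h(y_j)))$. By \ref{lem:count}\ref{c:number},
one of them has no wall that is bad in dimension $s$. By
\ref{lem:count}\ref{c:quiet}, we can take $y'=h(y_j)$.

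Finally, take $C+1$ consecutive disjoint intervals of the form
$I(y,g_0(y))$, starting at $y=q+1$. There are at most $C$ strata, so one
of these intervals is $0$-quiet. Apply the claim for $s=1,\dots,n$.
\end{proof}

\section{The volume and the index}\label{sec:index}

\begin{thm}\label{thm:dlt}
Under the assumptions of Theorem \ref{thm:main}, we have $(K_X+B)^n=v$.
Moreover, for some $y\le F_{n+1}^{(C)}(q)$, the model $(X_t,\Delta)$ of
Lemma \ref{lem:good} has a crepant birational morphism to $(X^\nu,B^\nu)$.
\end{thm}
\begin{proof}
Apply Theorem \ref{thm:chamber} with a sufficiently large elementary
function $g$. Take $t$ and $m\le h(y)$ from Lemma \ref{lem:good}, and put
$u=1/g(y)$. Then $D+uH$ is ample on $X_t$. Lemma
\ref{lem:nef}\ref{n:nef} with $u'=0$ shows, by induction on dimension,
that $D$ is nef on every stratum. In particular $D$ is nef.

The polynomial $(D+xH)^n$ equals $v_x$ on the chamber. It is therefore
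bounded by $C$ on $[1/(2y),1/y]$, and its coefficient of $x^j$ is at most
$Cy^j$ in absolute value. With Lemma \ref{lem:volume} this gives
\[
 |D^n-v_0|\le|D^n-v_u|+|v_u-v_0|\le Cyu .
\]
Since $q<y$, we can choose $g$ so that $Cyu<1/(2qm^n)$. If the constant
in Theorem \ref{thm:main} is large enough, then also
$|v_0-v|<1/(2qm^n)$. But $m^nD^n$ and $qv$ are integers. Hence $D^n=v$.

By convexity and \eqref{eq:true}, $a(\nu)\le a(\nu;X^\nu,B^\nu)$ for all
$\nu$. So on a common resolution, $D$ is the sum of $K_{X^\nu}+B^\nu$ and
an effective divisor. This gives $v\le v_0\le D^n=v$, with equality of
volumes on each component. Subtracting a nonzero effective divisor from a
nef and big divisor lowers the volume \cite{FKL16}. Therefore the two
pullbacks are equal. As $K_{X^\nu}+B^\nu$ is ample, $X_t\to X^\nu$ is a
crepant morphism.
\end{proof}

It remains to descend the bound on the index from $X_t$ to $X$. For this
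we use Koll\'ar's theory of sources.

\begin{saynum}\label{say:sources}
Through a point of an slc pair there is a unique minimal stratum, and it
is normal at that point \cite{Fuj14}. A \emph{source} of a stratum $W$ is
a stratum of a crepant dlt model of the normalization that is minimal
among those dominating $W$. We need the following facts.
\begin{itemize}
\item Any two sources of $W$ are crepant birational over $W$. When $K+B$
is Cartier, the map can be chosen to preserve Poincar\'e residues up to sign.
\item The crepant birational self-maps of a source over $W$ permute the
connected components of its general fiber transitively.
\end{itemize}
For normal pairs see \cite[4.40, 4.45]{Kol13}. The slc case follows,
because the fibers of the normalization are the equivalence classes
generated by the involution of the normalized conductor. This involution
is crepant and preserves residues up to sign \cite[\S5.1]{Kol13}.
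\end{saynum}

\begin{lem}\label{lem:generic}
Let $W$ be a stratum of $(X,B)$ and $S\subset X_t$ a source of $W$. Let
$S\to W_1\to W$ be the Stein factorization. Then the index $r_0$ of
$K_X+B$ at the generic point of $W$ and the degree $e$ of $W_1\to W$ are
at most $C$.
\end{lem}
\begin{proof}
To bound $r_0$, cut by general hyperplanes to make $W$ a point. Take the
local index one cover, which is slc because the coefficients are
standard. A generator of its Galois group multiplies a generator of the
log canonical sheaf by a primitive $r_0$-th root of unity $\zeta$. By
\ref{say:sources}, a source on the cover has a crepant birational
self-map that multiplies the residue by $\pm\zeta$. By
\ref{thm:known}\ref{k:index}, $r_0$ divides $2N_n$.

To bound $e$, put $N=N_n$. Let $\mathcal G$ be the image of the group of
crepant birational self-maps of $(S,\Delta_S)$ in $GL(H^0(\rd{ND_S}))$.
It is finite by \cite[1.1]{FG14}. By \ref{thm:known}\ref{k:index} and
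\ref{say:sources}, $e\le|\mathcal G|$. The space on which $\mathcal G$
acts lies in $H^0(N(K_T+E_T))$, so it has dimension at most $C$. By
Burnside's bound for linear groups of given exponent, it suffices to
bound the orders of the eigenvalues. We follow the classical argument of
Nakamura, Ueno and Deligne.

Let $\omega$ be an eigenform of a self-map. Its $N$-th root defines an
\'etale cover $U$ of $T\setminus(E_T\cup\operatorname{div}\omega)$, with a
top form $\alpha$ that has logarithmic poles at infinity. These covers lie
in a bounded family, so their Betti numbers are at most $C$. By
\cite[3.2.13]{Del71}, the class of $\alpha$ is nonzero in
$\varinjlim H^{\dim U}(U',\bC)$, the limit over dense open $U'\subset U$.

The self-map lifts birationally to $U$ and multiplies $\alpha$ by an
$N$-th root of the eigenvalue. Consider the smallest rational subspace of
the limit whose complexification contains $[\alpha]$. It is invariant and
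has dimension at most $C$. So the eigenvalue is a root of unity of
bounded degree, and hence of bounded order.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $y$, $t$ and $m$ as in Theorem \ref{thm:dlt}. Let $r$ be the index
of $K_X+B$ at a closed point $x$. It suffices to show that $r\le h(y)$.
Indeed, $h(y)!\,(K_X+B)$ is then Cartier, and
\ref{thm:known}\ref{k:va} finishes the proof.

Let $W$ be the minimal stratum through $x$, and use the notation of Lemma
\ref{lem:generic}. By minimality, $(S,\Delta_S)$ is klt over a
neighborhood of $x$. By the canonical bundle formula \cite{Kol07}, $W_1$
is then of klt type near a point $x_1$ over $x$. (On an affine
neighborhood, the nef moduli part can be absorbed into the boundary.)

Let $f$ be the dimension of a general fiber of $S\to W_1$, and let $d$ be
its degree with respect to $mL_t$. The number $(mL_t)^fD^{\dim W}\cdot S$
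is $d$ times the Iitaka volume of $D_S$. It is at most $Cm^n$, because
the restrictions of $L_t$ and $D$ are nef and bounded above by fixed
classes on $T$. By \ref{thm:known}\ref{k:index}, $d\le h(y)$.

Let $\widetilde X\to X$ be the index one cover of the analytic germ at
$x$. The reduced preimage $\widetilde W$ of $W$ is the minimal stratum of
$\widetilde X$, so it is irreducible. The map $\widetilde W\to W$ is
cyclic of degree $r/r_0$. Pull it back to the germ $(W_1,x_1)$, normalize,
and take a connected component $\widetilde W_1$. This is a cyclic cover of
$(W_1,x_1)$, of some degree $r_1$. It surjects onto $\widetilde W$, so
\[
 r\le r_0\,e\,r_1 .
\]

We bound the ramification of $\widetilde W_1$ along a prime divisor $w$
over $(W_1,x_1)$. The closure of the generic fiber of $S\to W_1$ in
projective space over $\cO_w$ has a special fiber of degree $d$. So there
is a prime divisor $G$ over $S$ such that $\ord_G$ restricts to
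$k\ord_w$, with $1\le k\le d$.

The pullback of $\widetilde W\to W$ to $S$ is obtained by extracting an
$r$-th root of the residue of a local generator of $r(K_X+B)$. Its
ramification index along $G$ is the denominator of $a^T(G)$. This divides
$m$, because $mD$ is Cartier. Hence the ramification index of
$\widetilde W_1$ along $w$ is at most $md$.

All inertia groups therefore lie in one subgroup of order at most
$(md)!$. The quotient of $\widetilde W_1$ by this subgroup becomes
\'etale on a resolution of $(W_1,x_1)$. By Takayama's theorem
\cite{Tak03}, a resolution of a klt germ is simply connected. So the
quotient is a trivial cover, and $r_1\le(md)!$. Together with Lemma
\ref{lem:generic}, this gives $r\le h(y)$.
\end{proof}

\section{Examples of stable pairs with close volumes}\label{sec:examples}

\begin{saynum}
Let $E\subset\bP^n$ be a union of $n+2k+2$ general hyperplanes, so that
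$K+E\sim(2k+1)H$ for a hyperplane $H$. Choose $2k$ of its
zero-dimensional strata, which we call \emph{corners}. At each corner
choose a finite set of primitive vectors $P\in\bZ_{>0}^n$, and put
\[
 \Pi=\{u\in\mathbb R^n_{\ge0}:\langle P,u\rangle\ge1\text{ for all }P\}.
\]
Let $X\to\bP^n$ be the toroidal blowup given at the corners by the normal
fans of these polyhedra. Let $B$ be the strict transform of $E$, and let
$G_j$ be the reduced exceptional divisor over the $j$-th corner. Then
\[
 K_X+B=H+\sum_{j=1}^{2k}(H-G_j).
\]
The divisor $-\sum G_j$ is relatively ample. The vertices of each $\Pi$
satisfy $\sum u_i\le1$, so each $H-G_j$ is semiample. Hence $K_X+B$ is
ample. The pair is lc because it is toroidal. So $(X,B)$ is stable, and
\[
 (K_X+B)^n=(2k+1)^n-\sum_{\text{corners}}n!\vol(\mathbb R^n_{\ge0}\setminus\Pi).
\]
We start with no vectors and add them one at a time. The \emph{remainder}
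$r=(K_X+B)^n-v$ is initially $1/q$.
\end{saynum}

\begin{lem}\label{lem:greedy}
Let $M\ge2$ be an integer with $0<r\le M^{-(n+1)^2}$. Let
$a\in\{1,\dots,M\}^{n-1}$. Suppose that the vectors already chosen at some
corner have the form $(a',b')$, where $a'\in\{1,\dots,M\}^{n-1}$ is
lexicographically larger than $a$. Then one can add a primitive vector
$(a,b)$ at this corner so that the new remainder lies in $(0,(1-2^{-n})r]$.
\end{lem}
\begin{proof}
Let $\lambda=(M^{n-2},\dots,M,1)$. Then
$\langle a',\lambda\rangle\ge\langle a,\lambda\rangle+1$ for all $a'$. So
the point $w=(\lambda,0)/(\langle a,\lambda\rangle+1)$ lies in $\Pi$. For
every $b$ it satisfies $\langle(a,b),w\rangle\le1-\delta$, where
$\delta=M^{-n}$.

Adding $(a,b)$ lowers the volume by
\[
 c(b)=n!\vol\{u\in\Pi:\langle(a,b),u\rangle<1\}.
\]
We have $c(b)\to0$ as $b\to\infty$. Since $w+\mathbb R^n_{\ge0}\subset\Pi$,
we also have $c(b)\ge\delta^n/(M^{n-1}b)$.

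Consider the numbers $b_j=1+a_1(M^n+j)$ for $j\ge0$. Each $(a,b_j)$ is
primitive. Since $b_0\le M^{n+2}$, we have $c(b_0)\ge r$. Since
$b_{j+1}\le(1+\delta)b_j$, the map $u\mapsto(u+w)/2$ sends the region for
$b_j$ into the region for $b_{j+1}$. So $c(b_{j+1})\ge2^{-n}c(b_j)$. The
first $b_j$ with $c(b_j)<r$ has the required property.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Put $\theta=(1-2^{-n})^{-1}$ and $\eta=(n+1)^{-2}$. Define nondecreasing
functions by
\[
 g_0(x)=\theta x,\qquad g_j(x)=g_{j-1}^{(\rd{x^\eta})}(x).
\]
Suppose that $1/r\ge x$, with $x$ large. Suppose that the first $n-1-j$
entries of $a$ are fixed, are at most $x^\eta$, and are lexicographically
smaller than those of all earlier vectors at the corner. We claim that by
adding vectors with these initial entries we can reach $1/r\ge g_j(x)$.

For $j=0$ this is Lemma \ref{lem:greedy}. For $j>0$, let the next entry
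run through $\rd{x^\eta},\dots,2,1$, and apply the case $j-1$ to each
value. Every entry of $a$ that is used is at most $r^{-\eta}$ when it is
introduced, and $r$ only decreases. So the lemma applies at each step with
$M=\rd{r^{-\eta}}$. Taking $j=n-1$, we see that an unused corner takes us
from $1/r\ge x$ to $1/r\ge g_{n-1}(x)$.

Next, $g_j(g_j(x))\ge F_{j+1}(x)$ for $1\le j\le n-1$ and all large
integers $x$. For $j=1$ this is clear from
$g_1(x)=\theta^{\rd{x^\eta}}x$. If it holds for $j$, then
\[
 g_{j+1}(x)\ge F_{j+1}^{(\rd{x^\eta/2})}(x)\ge F_{j+2}(\rd{x^\eta/2}).
\]
Since $g_{j+1}(x)\ge g_1(x)\ge(2x)^{1/\eta}$ for large $x$, it holds for $j+1$.

Thus two corners take us from $1/r\ge x$ to $1/r\ge F_n(x)$. Using all
$2k$ corners, we obtain $0<r\le1/F_n^{(k)}(q)$.
\end{proof}

\end{document}
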